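\documentclass[reqno,11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\Ombar}{\overline{\Om}}
\newcommand{\Bb}{\overline{B}}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tmax}{T_{max}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}
\title{Finite-time blow-up in a chemotaxis-haptotaxis model\\ with porous medium diffusion and quadratic logistic damping}
\author{Claude}
\date{Autonomous unpublished manuscript}
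\maketitle

\begin{abstract}
We study the Neumann problem for
\[
\left\{\begin{array}{l}
u_t=\na\cdot(D(u)\na u)-\chi\na\cdot(u\na v)-\xi\na\cdot(u\na w)+\mu u(1-u-w),\\
v_t=\Delta v-v+u,\\
w_t=-vw
\end{array}\right.
\]
in a smooth bounded domain $\Om\subset\R^n$, where $D(u)$ behaves like $\delta u^{m-1}$ for large $u$. Solutions are known to be bounded for every $\mu>0$ if $m>2-\frac4{n+2}$. We prove that finite-time blow-up occurs in every such domain if $n\ge5$, $1<m<2-\frac4n$, and $\mu/\chi$ is below a positive number depending only on $n$ and $m$. No symmetry is assumed. The blow-up is stable under small smooth perturbations of the data, and the data leading to it are dense with respect to the $L^2\times W^{1,2}$ norm of $(u_0,v_0)$. Near the unique blow-up point $x_*$, the density $u$ is comparable to $(T-t+\sqrt{\mu/\chi}\,|x-x_*|^2)^{-1/(2-m)}$. The result includes the fully parabolic Keller--Segel system with logistic source, $w\equiv0$. For $m\ge2-\frac4n$ we show that no singularity of this form exists.\\[0.2cm]
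{\bf Math Subject Classification (2020):} 35B44 (primary), 35K59, 35B35, 92C17\\
{\bf Keywords:} finite-time blow-up, logistic source, nonlinear diffusion, chemotaxis, haptotaxis
\end{abstract}

\section{Introduction}
An invading tumour secretes enzymes that dissolve the surrounding tissue. In the model of Chaplain and Lolas \cite{CL}, the cancer cells, of density $u$, move up the gradients of both the enzyme concentration $v$ and the tissue density $w$, and they proliferate logistically. With density-dependent motility and without tissue regeneration, the model reads \cite{TW}
\begin{equation}\label{sys}
\left\{\begin{array}{ll}
u_t=\na\cdot(D(u)\na u)-\chi\na\cdot(u\na v)-\xi\na\cdot(u\na w)+\mu u(1-u-w),&x\in\Om,\ t>0,\\[1mm]
v_t=\Delta v-v+u,&x\in\Om,\ t>0,\\[1mm]
w_t=-vw,&x\in\Om,\ t>0,\\[1mm]
\partial_\nu u=\partial_\nu v=\partial_\nu w=0,&x\in\partial\Om,\ t>0,\\[1mm]
(u,v,w)(x,0)=(u_0,v_0,w_0)(x),&x\in\Om.
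\end{array}\right.
\end{equation}
Two mechanisms in \eqref{sys} oppose aggregation: diffusion of porous medium type, $D(u)\sim\delta u^{m-1}$ with $m>1$, and the death term $-\mu u^2$. We ask whether they can fail together.

For $w\equiv0$ and $\mu=0$ one obtains the quasilinear Keller--Segel system. In balls of dimension $n\geq3$ it has radial solutions that blow up in finite time if $m=1$ \cite{W13} and, more generally, if $1\le m<2-\frac2n$ \cite{CS}; see also \cite{CF}. These proofs rest on an energy functional, which is lost when $\mu>0$.

With a logistic source, blow-up has been detected in systems whose second equation is elliptic. For subquadratic damping see \cite{W11} and, with nonlinear diffusion, \cite{BFL,Ta}. Quadratic damping with a small coefficient was reached, for linear diffusion, by Fuest \cite{Fu} when $n\ge5$ and by Liu, Wang and Zhou \cite{LWZ} when $n=3$. In the fully parabolic system with linear diffusion, large values of $\mu$ prevent blow-up \cite{W10,Ji}. Whether blow-up occurs for $n\ge3$ and small $\mu>0$ is a question recorded in \cite{LL} and still listed as open in \cite{TZK}.

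For \eqref{sys} itself, Tao and Winkler \cite{TW} proved global existence for a range of $m$. Li and Lankeit \cite{LL} asked which values of $m$ guarantee boundedness, and showed that $m>2-\frac2n$ is sufficient if $n\in\{2,3,4\}$. Wang \cite{Wa} obtained the same condition in all dimensions, and Zheng \cite{Z17} relaxed it to $m>\frac{2n}{n+2}=2-\frac4{n+2}$. The latter is also the known condition when $w\equiv0$ \cite{ZL,Ha}. Smaller exponents have been treated under largeness conditions on $\mu/\chi$ \cite{Jin,Z20,Ha}, and the remaining case is singled out as unknown in \cite{Z20}. None of these works shows that a restriction beyond $m>1$ is needed at all. This leads to the question
\begin{equation}\tag{Q}\label{Q}
\mbox{Can solutions of \eqref{sys} blow up although $m>1$ and $\mu>0$?}
\end{equation}

We answer \eqref{Q} affirmatively. We assume that $D\in C^3((0,\infty))$ is positive and that, for some $\delta>0$,
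\begin{equation}\label{D}
\frac{D(s)}{s^{m-1}}\to\delta,\qquad \frac{sD'(s)}{D(s)}\to m-1,\qquad \frac{s^2D''(s)}{D(s)}=O(1)\qquad\mbox{as }s\to\infty .
\end{equation}
This covers the non-degenerate prototype $D(s)=(s+1)^{m-1}$ and the degenerate one $D(s)=ms^{m-1}$. Initial data are taken from
\[
X:=\big\{(u_0,v_0,w_0)\in C^4(\Ombar)^3:\ u_0>0,\ v_0>0,\ w_0\ge0\mbox{ in }\Ombar,\ \ \partial_\nu u_0=\partial_\nu v_0=\partial_\nu w_0=0\big\},
\]
which carries the topology of $C^4(\Ombar)^3$. Such data generate a unique positive classical solution on a maximal interval $[0,\Tmax)$, see Lemma \ref{l:loc}. For $1<m<2$ we write
\begin{equation}\label{gamma}
\gamma:=\frac1{2-m},\qquad k:=\gamma-1=(m-1)\gamma .
\end{equation}

\begin{thm}\label{T1}
Let $n\ge5$, $1<m<2-\frac4n$ and $\eps\in(0,1)$. There are $c_*=c_*(n,m)>0$ and $\lambda_0=\lambda_0(n,m,\eps)>0$ with the following property. Let $\Om\subset\R^n$ be any bounded domain with smooth boundary, let $D$ satisfy \eqref{D}, and let
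\[
\chi>0,\qquad \xi\ge0,\qquad 0<\mu<\lambda_0\chi .
\]
Put
\begin{equation}\label{Ab}
A:=\Big(\frac{\gamma\delta}{\chi}\Big)^{\gamma},\qquad b:=\sqrt{\frac{c_*\mu}{2\chi}} .
\end{equation}
Then for all $(\tilde u,\tilde v,\tilde w)\in X$, $x_0\in\Om$ and $\eta>0$ there are $\rho\in(0,\eta)$ and an open set $\mathcal O\subset X$ such that:
\begin{itemize}
\item[(i)] $\mathcal O$ contains a triple $(u_0,v_0,\tilde w)$ with $\|u_0-\tilde u\|_{L^2(\Om)}+\|v_0-\tilde v\|_{W^{1,2}(\Om)}<\eta$.
\item[(ii)] For all data in $\mathcal O$, the solution of \eqref{sys} blows up at a time $T=\Tmax<\eta$. The function $u$ is bounded in $(\Om\setminus B_\rho(x_0))\times(0,T)$, and there is $x_*\in B_\rho(x_0)$ such that, with
\[
h(x,t):=T-t+\tfrac b2|x-x_*|^2,
\]
we have in $B_\rho(x_0)\times[0,T)$
\begin{equation}\label{profile}
\Big|\frac{u}{Ah^{-\gamma}}-1\Big|\le\eps,\qquad \Big|\frac{kv}{Ah^{-k}}-1\Big|\le\eps,\qquad |\na v|\le Ah^{\frac12-\gamma}.
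\end{equation}
\end{itemize}
\end{thm}

The constant $c_*$ is given explicitly in \eqref{cstar}. The upper bound on $m$ is exactly the limit for singularities of this shape:

\begin{thm}\label{T2}
Let $n\ge2$, $1<m<2$ and $m\ge2-\frac4n$. Let $D$ satisfy \eqref{D}, and let $\chi,\mu>0$ and $\xi\ge0$. Then there is no classical solution of \eqref{sys} on a finite interval $[0,T)$, with data in $X$, that satisfies
\[
K^{-1}h_1^{-\gamma}\le u\le Kh_1^{-\gamma},\qquad|\na v|\le Kh_1^{\frac12-\gamma},\qquad h_1:=T-t+|x-x_*|^2,
\]
in $B_\rho(x_*)\times[0,T)$ for some $K>1$ and some ball $B_\rho(x_*)\subset\Om$.
\end{thm}

\begin{rem}
Let $m_*(n)$ be the smallest number in $[1,\infty)$ above which boundedness holds for all $\chi,\xi,\mu>0$, say for $D(s)=(s+1)^{m-1}$. Theorem \ref{T1} gives a lower bound for it, and together with \cite{Z17} we obtain
\[
2-\frac4n\le m_*(n)\le2-\frac4{n+2}\qquad\mbox{for }n\ge5 .
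\]
We do not decide boundedness between these two numbers, since Theorem \ref{T2} excludes only one kind of singularity. Nor do we claim blow-up for $n\le4$. Some smallness of $\mu/\chi$ is necessary by \cite{Jin}.
\end{rem}

\begin{rem}
The choice $\tilde w\equiv0$ gives blow-up for the fully parabolic Keller--Segel system with the source $\mu u(1-u)$. Choosing $(\tilde u,\tilde v)=(1,1)$ shows that this happens for data arbitrarily close to the positive equilibrium in $L^2\times W^{1,2}$. Since $\gamma>1$, the death rate $\mu u(x_*,\cdot)$ is not integrable over $(0,T)$. The damping is therefore not a lower-order term, however small $\mu$ is.
\end{rem}

Let us describe the mechanism. Where $u$ is large, cells diffuse much faster than the enzyme. They therefore stay close to the equilibrium $\frac{\delta}{m-1}u^{m-1}=\chi v$, and $v$ nearly solves a semilinear heat equation with exponent $\frac1{m-1}$. Elliptic-parabolic reductions of this kind go back to Wolansky \cite{Wo}. The stable blow-up profile of the semilinear equation is the one in \eqref{profile}, but with a curvature $b$ that decays like $|\log(T-t)|^{-1}$ \cite{BK,MZ}.

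That behaviour is incompatible with $\mu>0$. The cells that die near $x_*$ have to be replaced from outside, and the necessary influx requires a deviation from equilibrium of relative size $\mu/(\chi b)$. The deviation depends nonlocally on the profile, and it has this size only if $m<2-\frac4n$. Our main observation is that it \emph{steepens} the peak. To leading order,
\[
(T-t)\,b'=\gamma\Big(c_*\frac\mu\chi-2b^2\Big)\qquad\mbox{with }c_*>0,
\]
which has the stable rest point \eqref{Ab}. A related effect, self-similar blow-up created by a damping gradient term in a scalar equation, was found in \cite{STW}. Without symmetry, $b$ becomes a matrix, and stability against anisotropic deformations follows from an explicit subsolution. To control the deviation from equilibrium we use a function of $u$ and $v$ whose evolution equation is free of cross-diffusion. Different combinations serve the same purpose in the boundedness proofs of \cite{W10,Ji}.

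Section \ref{s2} contains the local theory and the analysis of the limiting elliptic problem. Theorem \ref{T1} is proved in Section \ref{s3} by a continuity argument, and Theorem \ref{T2} in Section \ref{s4}.

\section{Preliminaries}\label{s2}
We write $B_r$ for the ball of radius $r$ about the origin and $\na^2$ for the Hessian. For matrices, $M:N=\tr(M^TN)$ and $|M|^2=M:M$. From linear parabolic theory we use the De Giorgi--Nash, $L^p$ and Schauder estimates in their local forms, up to the initial time and up to a Neumann boundary; see \cite[Ch.~III, IV]{LSU} and \cite[Ch.~IV--VII]{Lie}.

With $\cP(s):=\int_1^sD$ and $g:=\chi v+\xi w$, the first and third equations of \eqref{sys} become
\begin{gather}
\cP(u)_t=D(u)\Delta\cP(u)-\na g\cdot\na\cP(u)+uD(u)\big(\mu(1-u-w)-\Delta g\big),\label{Peq}\\
w=w_0e^{-W},\qquad W(x,t):=\int_0^tv(x,t')\,dt'.\label{wrep}
\end{gather}
By a classical solution on $[0,t_1]$ we mean one whose components lie in $C^{5/2,5/4}(\Ombar\times[0,t_1])$, with $u,v>0$.

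\begin{lem}\label{l:reg}
Let $G\subset\Ombar$ be relatively open, let $G'\subset G$ and $G''\subset G\cap\Om$ be compact, and let $\Lambda,T_0>0$. There is $C>0$ with the following property. If a classical solution on $[0,t_1]$, $t_1\le T_0$, has data in $X$ and satisfies $\|(u_0,v_0,w_0)\|_{C^4(G)}\le\Lambda$ and $u+\frac1u+v\le\Lambda$ in $G\times[0,t_1]$, then
\[
\|(u,v,w)\|_{C^{5/2,5/4}(G'\times[0,t_1])}+\|v\|_{C^{7/2,7/4}(G''\times[0,t_1])}\le C .
\]
\end{lem}
\begin{proof}
We shrink the spatial region at each step. By the $L^p$ estimates, $\na v$ is bounded, and by \eqref{wrep} so is $\na w$. Thus $u$ solves a uniformly parabolic equation in divergence form with bounded coefficients and data, and it is bounded in $C^{\alpha,\alpha/2}$ for some $\alpha\in(0,\frac12]$. The Schauder estimates bound $v$ in $C^{2+\alpha,1+\alpha/2}$. The same bound follows for $w$ from \eqref{wrep}, and then for $\cP(u)$ from \eqref{Peq}. We can now repeat these steps with $\alpha=\frac12$. The interior Schauder estimate for $\na v$ gives the bound on $G''$.
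\end{proof}

\begin{lem}\label{l:loc}
For data in $X$ there are a maximal $\Tmax\in(0,\infty]$ and a unique classical solution of \eqref{sys} on $[0,\Tmax)$. Moreover, $\na^3v\in C^0(\Om\times[0,\Tmax))$ and $\na^2v\in C^{2,1}(\Om\times(0,\Tmax))$. If $\Tmax<\infty$, then $u+\frac1u$ is unbounded in $\Om\times(0,\Tmax)$.
\end{lem}
\begin{proof}
This is the usual fixed point argument, cf.\ \cite[Lemma 2.1]{TW}. Let $\hat u$ satisfy $\hat u(\cdot,0)=u_0$ and $\|\hat u-u_0\|_{C^{1/2,1/4}(\Ombar\times[0,t_1])}\le\frac12\min u_0$. Solve the second equation with source $\hat u$ and define $w$ by \eqref{wrep}. Then solve \eqref{Peq} as a linear Neumann problem for $\cP(u)$, with $\hat u$ in place of $u$ in the coefficients and the source. By the Schauder estimates, $\hat u\mapsto\cP(u)$ is bounded and Lipschitz continuous from $C^{1/2,1/4}$ into $C^{5/2,5/4}$. For functions vanishing at $t=0$, the embedding of the latter space into the former has a norm that tends to zero with $t_1$. Hence $\hat u\mapsto u$ is a contraction for some $t_1$ that depends only on $\min u_0$ and the $C^{5/2}$ norms of the data. This gives existence and uniqueness. The regularity of $v$ follows from interior estimates. If $u$ is bounded then so is $v$, and therefore the last assertion follows from Lemma \ref{l:reg} with $G=G'=\Ombar$.
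\end{proof}

Fix $s_0>0$ such that $D\ge2$ on $[s_0,\infty)$. Wherever $u\ge s_0$, we measure the deviation from equilibrium by
\begin{equation}\label{Phi}
\Phi:=Q(u)-\chi v,\qquad Q(s):=\int_{s_0}^s\frac{D(s')-1}{s'}\,ds' .
\end{equation}
The term $-1$, which is the diffusivity of $v$, removes $\Delta v$ from the equation for $\Phi$.

\begin{lem}\label{l:Phi}
(i) Where $u>s_0$ we have, with $D=D(u)$ and $\ell:=\log u$,
\begin{equation}\label{Phieq}
\Phi_t=D\Delta\Phi+\na Q(u)\cdot\na\Phi-\mu Du+\cR,
\end{equation}
\[
\cR:=(\mu-\chi)u+\chi v+(D-1-uD')|\na\ell|^2+(D-1)\big(\mu(1-w)-\xi\Delta w-\xi\na\ell\cdot\na w\big).
\]
(ii) For $\lambda,p>0$ put
\[
D_\lambda(p):=\frac{D(Q^{-1}(\lambda p))}{(m-1)\lambda},\qquad U_\lambda(p):=\Big(\frac{\delta}{(m-1)\lambda}\Big)^{\frac1{m-1}}Q^{-1}(\lambda p).
\]
As $\lambda\to\infty$, we have $D_\lambda(p)\to p$ in $C^1_{loc}((0,\infty))$ and $U_\lambda(p)\to p^{\frac1{m-1}}$ in $C^2_{loc}((0,\infty))$, while $D_\lambda''$ stays locally bounded.
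\end{lem}
\begin{proof}
(i) Since $\na Q(u)=(D-1)\na\ell$, the flux in the first equation is $u\na(\Phi+\ell-\xi w)$. Hence
\begin{align*}
\ell_t&=\Delta(\Phi+\ell-\xi w)+\na\ell\cdot\na(\Phi+\ell-\xi w)+\mu(1-u-w),\\
\chi v_t&=(D-1)\Delta\ell+uD'|\na\ell|^2-\Delta\Phi+\chi(u-v).
\end{align*}
In $\Phi_t=(D-1)\ell_t-\chi v_t$ the terms with $\Delta\ell$ cancel, and \eqref{Phieq} remains.

(ii) By \eqref{D}, $(m-1)Q(s)\sim D(s)\sim\delta s^{m-1}$, which gives locally uniform convergence. The statements on derivatives follow from \eqref{D} and the identities
\[
D_\lambda'=\frac{sD'(s)}{(m-1)(D(s)-1)}\Big|_{s=Q^{-1}(\lambda p)},\qquad \frac{U_\lambda'}{U_\lambda}=\frac1{(m-1)D_\lambda-\lambda^{-1}} .\qedhere
\]
\end{proof}

From now until the end of Section \ref{s3} we assume $n\ge5$ and $1<m<2-\frac4n$, that is,
\[
1<\gamma<\tfrac n4 .
\]
The letter $C$ and the symbol $O(\cdot)$ refer to constants that depend only on $n$ and $m$. We put $c_1:=\frac12(n-4\gamma)$ and fix $\kappa_0\in(0,\frac1{10}]$ such that
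\begin{equation}\label{kappa0}
n-\sqrt n\,\kappa_0-4\gamma\frac{(1+\kappa_0)^2}{1-\kappa_0}\ge c_1 .
\end{equation}
For a symmetric matrix $M$ with $|M-I|\le\kappa_0$ and $y\in\R^n$ let
\[
Z_M(y):=1+\tfrac12\,y\cdot My,\qquad L_M\phi:=\Delta\phi-\gamma\frac{My}{Z_M}\cdot\na\phi=Z_M^\gamma\,\na\cdot(Z_M^{-\gamma}\na\phi).
\]

\begin{lem}\label{l:ell}
We have
\begin{equation}\label{barrier}
L_MZ_M^{-k}\le-kc_1Z_M^{-\gamma}.
\end{equation}
If $g$ is smooth and $|g|\le Z_M^{-\gamma}$, then $L_M\phi=g$ has exactly one solution on $\R^n$ that vanishes at infinity. It satisfies $|\phi|\le CZ_M^{-k}$ and $|\na\phi|\le CZ_M^{-k-1/2}$.
\end{lem}
\begin{proof}
We compute $L_MZ_M^{-k}=-kZ_M^{-\gamma}(\tr M-2\gamma|My|^2/Z_M)$, so \eqref{barrier} follows from \eqref{kappa0}. Solve $L_M\phi=g$ with zero boundary values on an increasing sequence of balls, and use $\pm(kc_1)^{-1}Z_M^{-k}$ as barriers. A subsequence converges to a solution with the stated bound. The maximum principle gives uniqueness, and interior estimates on balls of radius $\frac14Z_M(y)^{1/2}$ about $y$ bound the gradient.
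\end{proof}

Let $\phi_M$ be the solution of $L_M\phi_M=Z_M^{-\gamma}$ given by Lemma \ref{l:ell}. It will describe $\Phi$ near a peak whose Hessian is $bM$. Its influence on that Hessian is expressed by
\begin{equation}\label{G}
\cG(M):=-\na^2(Z_M^k\phi_M)(0)=-k\phi_M(0)M-\na^2\phi_M(0).
\end{equation}
We also define
\begin{equation}\label{cstar}
a(q):=\int_0^1\lambda^{n-1}\Big(\frac{1+q}{1+\lambda^2q}\Big)^{2\gamma}d\lambda\quad(q\ge0),\qquad c_*:=\int_0^\infty(1+q)^{-k}a'(q)\,dq .
\end{equation}
Here $a'>0$ and $\frac1n\le a\le\frac1{n-4\gamma}$, so that $0<c_*<\infty$. The next lemma is the source of both the existence and the stability of the blow-up.

\begin{lem}\label{l:F}
Let $\cF(M):=-2M^2+\frac2{c_*}\cG(M)$. There are $\kappa_1\in(0,\kappa_0]$ and $c_2>0$, depending only on $n$ and $m$, such that
\[
(M-I):\cF(M)\le-c_2|M-I|^2\qquad\mbox{whenever }|M-I|\le\kappa_1 .
\]
\end{lem}
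\begin{proof}
Write $q=\frac12|y|^2$ and $Z=Z_I=1+q$, and let primes denote derivatives with respect to $q$.

\emph{Step 1: $M=I$.} Integrating $\na\cdot(Z^{-\gamma}\na\phi)=Z^{-2\gamma}$ over balls shows that $\phi_I=f(q)$, where $f'=Z^{-\gamma}a$ and $f(\infty)=0$. In particular,
\begin{equation}\label{fa}
2qf''+\Big(n-\frac{2\gamma q}Z\Big)f'=Z^{-\gamma},\qquad 2qa'+\Big(n-\frac{4\gamma q}Z\Big)a=1 .
\end{equation}
The function $P:=-kf-Zf'$ vanishes at infinity and satisfies $P'=-Z^{-k}a'$. Hence $P>0$ and $P(0)=c_*$, which means that $\cG(I)=c_*I$.

\emph{Step 2: linearization.} Let $M=I+S$ with $\tr S=0$, and put $Y:=\frac12y\cdot Sy$. For a function $\psi=\psi(q)$ we have
\[
L_I(\psi Y)=(\cM\psi)Y,\qquad \cM\psi:=2q\psi''+\Big(n+4-\frac{2\gamma q}Z\Big)\psi'-\frac{2\gamma}Z\psi .
\]
The operator $\cM$ is the radial part of $\Delta-\gamma Z^{-1}y\cdot\na-2\gamma Z^{-1}$ in $\R^{n+4}$, and
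\[
\cM Z^{-\gamma}=-\gamma Z^{-\gamma-1}\Big(n+6-(4\gamma+2)\frac qZ\Big)\le-4\gamma Z^{-\gamma-1}.
\]
As in Lemma \ref{l:ell}, we therefore find a smooth solution of
\[
\cM\psi=2\gamma Z^{-2}f'-\gamma Z^{-\gamma-1}
\]
with $|\psi|\le CZ^{-\gamma}$ and $|\na(\psi Y)|\le C|S|Z^{-k-1/2}$. Now
\[
Z_M^{-\gamma}=Z^{-\gamma}-\gamma Z^{-\gamma-1}Y+O(|S|^2Z^{-\gamma}),\qquad \frac{My}{Z_M}=\frac yZ+\frac{Sy}Z-\frac{Yy}{Z^2}+O(|S|^2Z^{-1/2}),
\]
and $(\frac{Sy}Z-\frac{Yy}{Z^2})\cdot\na\phi_I=2Z^{-2}f'Y$. By the choice of $\psi$, the remainder $e:=\phi_M-\phi_I-\psi Y$ thus satisfies $|L_Me|\le C|S|^2Z_M^{-\gamma}$ on $\R^n$ and $\|L_Me\|_{C^1(B_1)}\le C|S|^2$. Lemma \ref{l:ell} and the interior Schauder estimate give $|e(0)|+|\na^2e(0)|\le C|S|^2$, so that
\[
\cG(I+S)=c_*I+c_{**}S+O(|S|^2),\qquad c_{**}:=-kf(0)-\psi(0).
\]
By uniqueness, $\phi_{\lambda M}(y)=\lambda^{-1}\phi_M(\sqrt\lambda\,y)$ for $\lambda$ near $1$, and hence $\cG(\lambda M)=\cG(M)$. For a general small symmetric $S$ with trace-free part $S^\circ$ it follows that $\cG(I+S)=c_*I+c_{**}S^\circ+O(|S|^2)$. Consequently,
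\[
S:\cF(I+S)=-4|S|^2+\frac{2c_{**}}{c_*}|S^\circ|^2+O(|S|^3).
\]
It remains to show that $c_{**}<2c_*$.

\emph{Step 3: the sign.} Differentiating the first identity in \eqref{fa} gives
\[
\cM f'-\cM\psi=2f''-\frac{2\gamma}Zf'=2Z^{-\gamma}a'-4\gamma Z^{-\gamma-1}a .
\]
Differentiating the second gives $2qa''+(n+2-4\gamma q/Z)a'=4\gamma Z^{-2}a$. Since $P'=-Z^{-k}a'$, we obtain
\begin{align*}
\cM P&=-Z^{-k}\Big(2qa''+\Big(n+4-(4\gamma-2)\frac qZ\Big)a'\Big)-\frac{2\gamma}ZP\\
&=-4\gamma Z^{-\gamma-1}a-(2+4q)Z^{-\gamma}a'-\frac{2\gamma}ZP .
\end{align*}
Therefore
\[
\cM(f'-P-\psi)=4Z^{-k}a'+\frac{2\gamma}ZP>0 .
\]
The function $f'-P-\psi$ vanishes at infinity and cannot have a nonnegative maximum, so it is negative. At $q=0$ this reads $\psi(0)>f'(0)-c_*$, whence $c_{**}<-kf(0)-f'(0)+c_*=2c_*$.
\end{proof}

\section{Blow-up of solutions. Proof of Theorem \ref{T1}}\label{s3}
We may assume that $x_0=0$. With $A$ and $b$ from \eqref{Ab}, we introduce new unknowns $z>0$ and $\theta>0$ by
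\[
v=\frac Akz^{-k},\qquad u=\theta Az^{-\gamma}.
\]
The constant $A$ is chosen so that $\delta(Az^{-\gamma})^{m-1}=(m-1)\chi v$. The second equation of \eqref{sys} turns into
\begin{equation}\label{zeq}
z_t=\Delta z-\gamma\frac{|\na z|^2}z+\frac zk-\theta .
\end{equation}
We shall show that $z_t$ stays close to $-1$, so that $z$ reaches zero in finite time.

Let $\rho,\tau\in(0,1)$ with $\Bb_{2\rho}\subset\Om$, and let $\Lambda_0,\Lambda>1$. We call data in $X$ \emph{admissible} if $u_0>s_0$ in $\Bb_\rho$ and
\begin{gather}
\big\|z(\cdot,0)-\tau-\tfrac b2|x|^2\big\|_{C^4(\Bb_\rho)}<\frac\tau2,\qquad\|\Phi(\cdot,0)\|_{C^3(\Bb_\rho)}<1,\label{A1}\\
\|w_0\|_{C^4(\Ombar)}<\Lambda_0,\qquad\|(u_0,v_0)\|_{C^4(\Ombar\setminus B_{\rho/4})}+\|1/u_0\|_{C^0(\Ombar\setminus B_{\rho/4})}<\Lambda .\label{A2}
\end{gather}
The admissible data form an open subset of $X$.

\medskip\noindent\textbf{Order of the parameters.} First we fix $\kappa\in(0,\kappa_1]$, depending on $n,m,\eps$. Next, $b$ is required to be small in terms of $n,m,\kappa$ only; this determines $\lambda_0$. Then $\rho$ is chosen small, depending on $b$, $\Lambda_0$, $\Om$ and the coefficients of \eqref{sys}. Finally $\Lambda$ is fixed, and $\tau$ is chosen small depending on all the preceding quantities. We write $o(1)$ for any quantity that the last two choices, of $\rho$ and $\tau$, make as small as we please, uniformly with respect to the admissible data, the time $t_1$ below, and the point under consideration. In particular, such a quantity may be assumed to be smaller than any given power of $b$.

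\medskip
In Lemmata \ref{l:basic}--\ref{l:hess} we consider a solution with admissible data and assume that, for some $t_1\in(0,\Tmax)$,
\begin{equation}\tag{H}\label{H}
\left\{\begin{array}{ll}
|z_t+1|\le\frac12,\quad|\na^2z-bI|\le\kappa b,\quad|\na^3z|\le b^{3/2}z^{-1/2}&\mbox{in }\Bb_\rho\times[0,t_1],\\[1.5mm]
|\theta-1|\le b^{1/2},\quad|\na\theta|\le b^{1/2}z^{-1/2}&\mbox{in }\Bb_\rho\times[0,t_1],\\[1.5mm]
\frac12u_0\le u\le2u_0&\mbox{in }(\Ombar\setminus B_\rho)\times[0,t_1].
\end{array}\right.
\end{equation}
Our aim is to prove that all these inequalities are then strict. We begin with their direct consequences.

\begin{lem}\label{l:basic}
We have $t_1\le3\tau$, and the following holds in $\Bb_\rho\times[0,t_1]$.

(i) $|z-\frac b2|x|^2|\le4\tau$ and $z\le b\rho^2$. Thus $z$, $1/v$, $1/u$, $1/D(u)$ and $1/(uz)$ are $o(1)$.

(ii) The minimum $\zeta(t)$ of $z(\cdot,t)$ over $\Bb_\rho$ is attained at a unique point $x(t)$, and $b|x(t)|^2\le C\tau$. Moreover $\zeta\le\frac32\tau$, $\zeta\in C^1$, $\zeta'(t)=z_t(x(t),t)$, and
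\begin{equation}\label{convex}
\tfrac{1-\kappa}2\,b|x-x(t)|^2\le z-\zeta\le\tfrac{1+\kappa}2\,b|x-x(t)|^2,\qquad|\na z|^2\le\frac{2(1+\kappa)^2}{1-\kappa}b(z-\zeta)\le3b(z-\zeta).
\end{equation}

(iii) $|\na\log u|\le C(b/z)^{1/2}$, and $|\na^jw|\le C\Lambda_0(b/z)^{j/2}$ for $0\le j\le3$. Also $\cR=o(1)D(u)u$.

(iv) There is $C'>0$, independent of $\tau$, $t_1$ and the admissible data, such that for $t\le t_1$ and $N:=\Bb_\rho\setminus B_{\rho/2}$,
\[
\|u(\cdot,t)-u_0\|_{C^2(\Ombar\setminus B_{\rho/2})}+\|\Phi(\cdot,t)-\Phi(\cdot,0)\|_{C^2(N)}+\|z(\cdot,t)-z(\cdot,0)\|_{C^3(N)}\le C'\tau^{1/4}.
\]
\end{lem}
\begin{proof}
From $0<z(0,t_1)\le\frac32\tau-\frac12t_1$ we get $t_1\le3\tau$. Part (i) follows from \eqref{A1} and $-\frac32\le z_t\le-\frac12$. By (i), a minimum point satisfies $b|x(t)|^2\le11\tau$ and is thus interior. The rest of (ii) follows from the bound on $\na^2z$.

The estimate for $\na\log u=\na\theta/\theta-\gamma\na z/z$ is now clear. Likewise $|\na^jv|\le Cv(b/z)^{j/2}$ for $j\le3$. As $z$ decreases in time, integration gives $|\na^jW|\le CW(b/z)^{j/2}$. Since $b/z\ge1$ and $(1+W)^3e^{-W}\le C$, the bound for $w$ follows from \eqref{wrep}. Hence $|\cR|$ is at most $u+D(u)/z$ times a constant independent of $\rho$ and $\tau$, and (i) completes the proof of (iii).

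For (iv), note that $u$, $1/u$ and $v$ are bounded independently of $\tau$ outside $B_{\rho/4}$. In $\Bb_\rho\setminus B_{\rho/4}$ this follows from (i) and \eqref{H}. In $\Ombar\setminus B_\rho$ it follows from \eqref{H}, \eqref{A2} and the maximum principle for $v$. We apply Lemma \ref{l:reg} with $G=\Ombar\setminus\Bb_{\rho/4}$ and use the H\"older continuity in time that it provides.
\end{proof}

The condition $n>4\gamma$ now allows us to keep the cells close to equilibrium.

\begin{lem}\label{l:sup}
We have $|\Phi|\le Cb\chi v$ in $\Bb_\rho\times[0,t_1]$.
\end{lem}
\begin{proof}
Let $\lambda:=5b/(c_1c_*)$. On the parabolic boundary of $B_\rho\times(0,t_1]$ we have $|\Phi|\le2<\lambda\chi v$, by \eqref{A1} and Lemma \ref{l:basic}. Suppose that $\pm\Phi=\lambda\chi v$ occurs for the first time at some point. There
\[
\pm\Phi_t\ge\lambda\chi v_t,\qquad\pm\na\Phi=\lambda\chi\na v,\qquad\pm\Delta\Phi\le\lambda\chi\Delta v .
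\]
Moreover $Q(u)=(1\pm\lambda)\chi v$ and $\na Q(u)=(1\pm\lambda)\chi\na v$ at this point, so that
\[
\na Q(u)=-kQ(u)\frac{\na z}z=-(\gamma+o(1))D\frac{\na z}z .
\]
With $u_*:=Az^{-\gamma}$ we have $\na v=-u_*\na z$, $\Delta v=-u_*(\Delta z-\gamma|\na z|^2/z)$, $|v_t|\le2u_*=o(1)Du_*$ and $u\le2u_*$. Hence \eqref{Phieq} and Lemma \ref{l:basic} (iii) yield
\[
0\le-\lambda\chi Du_*\Big(\Delta z-2\gamma\frac{|\na z|^2}z\Big)+(2\mu+o(1))Du_* .
\]
By \eqref{H}, \eqref{convex} and \eqref{kappa0}, the bracket is at least $c_1b$. Since $\mu=2\chi b^2/c_*$, we arrive at $0\le-\chi b^2/c_*+o(1)$, a contradiction.
\end{proof}

To estimate derivatives of $\Phi$ we pass to the time scale of cell diffusion. Given $(\bar x,\bar t)\in\Bb_\rho\times[0,t_1]$, let $\bar z$ and $\bar v$ be the values of $z$ and $v$ at this point, and set
\[
\bar u:=A\bar z^{-\gamma}=\frac{k\bar v}{\bar z},\qquad\bar D:=(m-1)\chi\bar v,\qquad\bar r:=\sqrt{\bar z/b}\le\rho,\qquad\beta:=\frac{k\mu}{\chi b}=\frac{2k}{c_*}\,b .
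\]
In the variables $y=(x-\bar x)/\bar r$ and $s=\bar D(t-\bar t)/\bar r^2$ we consider
\[
Z:=\frac z{\bar z},\qquad\phi:=\frac{\Phi}{\beta\chi\bar v},\qquad p:=\frac{Q(u)}{\chi\bar v}=Z^{-k}+\beta\phi .
\]
Derivatives of these three functions are always taken with respect to $y$ and $s$. Let $\hat D:=D_{\chi\bar v}$ and $\hat U:=U_{\chi\bar v}$ be as in Lemma \ref{l:Phi} (ii), so that $D(u)=\bar D\hat D(p)$ and $u=\bar u\hat U(p)$. Since $\beta\chi\bar v\bar D/\bar r^2=\mu\bar D\bar u$, equation \eqref{Phieq} becomes
\begin{equation}\label{phieq}
\phi_s=\hat D(p)\Delta\phi+\frac1{m-1}\na p\cdot\na\phi-\hat D(p)\hat U(p)+\hat\cR,\qquad\hat\cR:=\frac{\cR}{\mu\bar D\bar u}.
\end{equation}
Furthermore, \eqref{H} and \eqref{convex} give
\begin{equation}\label{Zest}
Z_s=\frac{z_t}{b\bar D}=o(1),\qquad|\na Z|^2\le3Z,\qquad|\na^2Z-I|\le\kappa,\qquad|\na^3Z|\le Z^{-1/2}.
\end{equation}

\begin{lem}\label{l:schauder}
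There is $\alpha=\alpha(n,m)\in(0,1)$ such that $\|\phi(\cdot,0)\|_{C^{2+\alpha}(\Bb_{1/8})}\le C$ whenever $|\bar x|\le\frac34\rho$. Moreover,
\begin{equation}\label{Phider}
|\na^j\Phi|\le Cb\chi v\,(b/z)^{j/2}\qquad\mbox{in }\Bb_\rho\times[0,t_1],\quad j=0,1,2 .
\end{equation}
\end{lem}
\begin{proof}
Let $|\bar x|\le\frac34\rho$, and let $\cC_r$ be the set of $(y,s)$ with $|y|\le r$, $-r^2\le s\le0$ and $t\ge0$. Then $\cC_{1/4}$ corresponds to a subset of $\Bb_\rho\times[0,t_1]$. On $\cC_{1/4}$ we have $\frac12\le Z\le2$ by \eqref{Zest}, and thus $|\phi|\le C$ and $C^{-1}\le p\le C$ by Lemma \ref{l:sup}. Lemma \ref{l:basic} (iii) gives $|\na p|\le C$ and $\hat\cR=o(1)$. If $\cC_{1/4}$ reaches $t=0$, then the initial values of $\phi$ are $o(1)$ in $C^3$ by \eqref{A1}.

By Lemma \ref{l:Phi} (ii), we may therefore regard \eqref{phieq} as a linear, uniformly parabolic equation with coefficients and source bounded by $C$. This remains true in divergence form, because $\na\hat D(p)=\hat D'(p)\na p$ is bounded. The De Giorgi--Nash estimate bounds $\phi$, and hence $p$, in a H\"older space on a smaller cylinder. The leading coefficient thus has a controlled modulus of continuity, and the $L^p$ estimates bound $\na\phi$ in a H\"older space on a still smaller cylinder. By interpolation in \eqref{Zest}, $\na Z$ is H\"older continuous as well, and so is $\na p$.

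It remains to bound a H\"older norm of $\hat\cR$. We have $|\na_y^jw|\le C\Lambda_0$ for $j\le3$, and $w_s=-\bar r^2vw/\bar D=o(1)$. By interpolation, $w$, $\na_yw$ and $\Delta_yw$ are bounded in $C^{2/3,1/3}$. Also
\[
\na_y\ell=\frac{\hat U'(p)}{\hat U(p)}\na p,\qquad uD'(u)=\bar D\,\frac{\hat D'(p)\hat U(p)}{\hat U'(p)} .
\]
So each term of $\hat\cR$ is a function whose H\"older norm is bounded independently of $\rho$ and $\tau$, multiplied by one of the factors $1/\bar D$, $1/\bar u$ and $1/(\bar u\bar r^2)$. These factors are $o(1)$, and hence the H\"older norm of $\hat\cR$ is $o(1)$. The Schauder estimate on $\cC_{1/8}$ now gives the first assertion.

Evaluating it at $y=0$ proves \eqref{Phider} for $|x|\le\frac34\rho$. For the remaining $x$, \eqref{A1} and Lemma \ref{l:basic} (iv) show that $|\na^j\Phi|\le C$, which is stronger.
\end{proof}

We can now improve three of the inequalities in \eqref{H} and derive an equation for
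\[
E:=\na^2z-bI .
\]

\begin{lem}\label{l:theta}
In $\Bb_\rho\times[0,t_1]$ we have
\begin{equation}\label{imp1}
|\theta-1|\le Cb,\qquad|\na\theta|\le Cb^{3/2}z^{-1/2},\qquad|z_t+1|\le Cb .
\end{equation}
For $t>0$ the matrix $E$ satisfies $E_t-\Delta E=F/z$, where $|F|\le Cb^2$. More precisely,
\begin{equation}\label{Fexp}
F(\bar x,\bar t)=-\gamma b^2\,\na^2\Big(\frac{|\na Z|^2}Z+\frac2{c_*}Z^k\phi\Big)(0,0)+O(b^3).
\end{equation}
\end{lem}
\begin{proof}
By \eqref{Phider} and \eqref{Zest}, the functions $\phi$ and $Z$ and their spatial derivatives up to order two are bounded by $C$ at $(0,0)$. Since $\theta=Z^\gamma\hat U(p)$, Lemma \ref{l:Phi} (ii) gives
\[
\theta=(1+\beta Z^k\phi)^{\frac1{m-1}}+o(1)=1+\frac{2\gamma}{c_*}\,b\,Z^k\phi+O(b^2)
\]
at $(0,0)$, and this expansion also holds for the first and second derivatives with respect to $y$. This proves the bounds for $\theta$, and the bound for $z_t$ then follows from \eqref{zeq}.

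Differentiating \eqref{zeq} twice yields the equation for $E$, with $F=z\na_x^2(-\gamma|\na_xz|^2/z+z/k-\theta)$. We have $|\na_xz|^2/z=b|\na Z|^2/Z$, and at $(\bar x,\bar t)$ also $z\na_x^2=b\na_y^2$ and $z\na_x^2z=o(1)$. This gives \eqref{Fexp}, and $|F|\le Cb^2$ follows by \eqref{Zest}.
\end{proof}

Because $F$ is of order $b^2$, the Hessian of $z$ varies slowly in space.

\begin{lem}\label{l:third}
We have $|\na^3z|\le Cb^2z^{-1/2}$ in $\Bb_\rho\times[0,t_1]$.
\end{lem}
\begin{proof}
For $|x|\ge\rho/2$ we have $\na^3z=o(1)$ by \eqref{A1} and Lemma \ref{l:basic} (iv). Let $|x|\le\rho/2$, and choose $\varphi\in C_0^\infty(B_\rho;[0,1])$ with $\varphi=1$ on $B_{3\rho/4}$. On $\R^n$,
\[
(\partial_t-\Delta)(\varphi E)=\varphi F/z-2\na\varphi\cdot\na E-E\Delta\varphi .
\]
By \eqref{H} and Lemma \ref{l:basic} (i), the last two terms are bounded independently of $\tau$. Since $t_1\le3\tau$ and $\na(\varphi E)(\cdot,0)=o(1)$, Duhamel's formula with the heat kernel $\Gamma$ gives
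\[
|\na E(x,t)|\le o(1)+Cb^2\int_0^t\int_{B_\rho}\frac{|\na\Gamma(x-x',t-t')|}{z(x',t')}\,dx'\,dt' .
\]
By \eqref{convex}, $\sqrt z$ is $1$-Lipschitz in space, and by \eqref{H} we have $z(x',t')\ge z(x',t)+\frac12(t-t')$. Hence
\[
z(x,t)+t-t'\le2z(x',t')+2|x-x'|^2\le2z(x',t')\Big(1+\frac{2|x-x'|^2}{t-t'}\Big).
\]
As $\int_{\R^n}|\na\Gamma(x,s)|(1+2|x|^2/s)\,dx=Cs^{-1/2}$, the double integral is at most
\[
C\int_0^\infty\frac{ds}{\sqrt s\,(z(x,t)+s)}=C\pi\,z(x,t)^{-1/2}.\qedhere
\]
\end{proof}

To keep $E$ small we need the precise value of $F$, but only near the peak. We measure the distance from the peak by
\[
\sigma:=1-\frac{\zeta(t)}{z(x,t)}\in[0,1).
\]

\begin{lem}\label{l:core}
Let $\eps'>0$. If $b$ is sufficiently small in terms of $n,m,\eps'$, then at every point $(\bar x,\bar t)\in\Bb_\rho\times[0,t_1]$ with $\bar t\ge\tau/8$ and $\sigma(\bar x,\bar t)\le b^{1/4}$ we have
\[
|F(\bar x,\bar t)-\gamma b^2\cF(M)|\le\eps'b^2,\qquad M:=b^{-1}\na^2z(\bar x,\bar t).
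\]
\end{lem}
\begin{proof}
We rescale about $(\bar x,\bar t)$ and work in the cylinder $\cC:=\Bb_R\times[-\Sigma,0]$. The numbers $R,\Sigma>1$ will depend only on $n,m,\eps'$, and $C_R$ denotes constants that depend only on $n,m,R$.

We have $\bar z\le2\zeta(\bar t)\le3\tau$, so that $|\bar x|+\bar r\le C\sqrt{\tau/b}$. In the original time variable, the height of $\cC$ is $\Sigma\bar z/(b\bar D)=o(1)\tau$. Thus $\cC$ corresponds to a subset of $B_{\rho/2}\times(0,t_1]$. On $\cC$ we have $Z\ge\frac12$, because $\zeta$ decreases. From \eqref{convex} and Lemma \ref{l:third} we get
\[
|\na Z(0,0)|\le2b^{1/8},\qquad|\na^3Z|\le Cb^{1/2}.
\]
By Taylor's formula, $\|Z(\cdot,0)-Z_M\|_{C^2(\Bb_R)}\le C_Rb^{1/8}$. Interpolating in \eqref{Zest}, we also see that $\|Z(\cdot,s)-Z(\cdot,0)\|_{C^1(\Bb_R)}=o(1)$ for $s\in[-\Sigma,0]$. By \eqref{Phider}, $|\na^j\phi|\le CZ^{-k-j/2}$ on $\cC$ for $j\le2$. Hence $p$ and $\na p$ differ from $Z_M^{-k}$ and $\na Z_M^{-k}$ by at most $C_Rb^{1/8}$. Recalling that $\frac k{m-1}=\gamma$, we infer from \eqref{phieq} and Lemma \ref{l:Phi} (ii) that
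\[
\big|\phi_s-Z_M^{-k}(L_M\phi-Z_M^{-\gamma})\big|\le C_Rb^{1/8}\qquad\mbox{in }\cC .
\]
So $e:=\phi-\phi_M$ satisfies $|e_s-Z_M^{-k}L_Me|\le C_Rb^{1/8}$ and $|e|\le CZ_M^{-k}$ in $\cC$.

By \eqref{barrier}, we have $-Z_M^{-k}L_MZ_M^{-k}\ge\omega_RZ_M^{-k}$ in $B_R$, where $\omega_R:=kc_1(1+R^2)^{-\gamma}$. The comparison principle therefore gives
\[
|e|\le CR^{-2k}+\big(C\exp(-\omega_R(s+\Sigma))+C_Rb^{1/8}\big)Z_M^{-k}\qquad\mbox{in }\cC .
\]
Choosing first $R$ large, then $\Sigma$ large and then $b$ small, we make $e(\cdot,0)$ as small as we wish in $C^0(\Bb_{1/8})$. By Lemma \ref{l:schauder} and the elliptic Schauder estimate for $\phi_M$, it is bounded by $C$ in $C^{2+\alpha}(\Bb_{1/8})$. Hence it is also as small as we wish in $C^2(\Bb_{1/8})$. Finally, at $(0,0)$,
\[
\na^2\frac{|\na Z|^2}Z=2M^2+O(b^{1/8}),\qquad\na^2(Z^k\phi)=k\phi M+\na^2\phi+O(b^{1/8}).
\]
The claim follows from \eqref{Fexp} and \eqref{G}.
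\end{proof}

\begin{lem}\label{l:hess}
We have $|E|\le\frac\kappa2b+b^{3/2}$ in $\Bb_\rho\times[0,t_1]$.
\end{lem}
\begin{proof}
We show that $|E|<\Theta:=\frac\kappa2b+b^{3/2}\sigma$. On the parabolic boundary of $B_\rho\times(0,t_1]$ we have $E=o(1)$, by \eqref{A1} and Lemma \ref{l:basic} (iv). For $t\le\tau/8$ we have $z\ge\tau/4$ and thus $|F|/z\le Cb^2/\tau$. For these $t$ the maximum principle gives $|E|\le Cb^2<\frac\kappa2b$.

Suppose that $|E|=\Theta$ occurs for the first time at $(\bar x,\bar t)$. Then $\bar x\in B_\rho$, $\bar t>\tau/8$ and $E(\bar x,\bar t)\ne0$. By \eqref{imp1} and Lemma \ref{l:basic} (ii),
\[
z\sigma_t=-\zeta'+(1-\sigma)z_t=\sigma+O(b),\qquad z\Delta\sigma=(1-\sigma)\Big(\Delta z-\frac{2|\na z|^2}z\Big)=O(b).
\]
Since $(\partial_t-\Delta)|E|\le E:F/(z|E|)$ where $E\neq0$, we obtain at $(\bar x,\bar t)$
\begin{equation}\label{touch}
\frac{E:F}{|E|}\ge z(\partial_t-\Delta)\Theta\ge b^{3/2}(\sigma-Cb).
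\end{equation}
As $|F|\le Cb^2$, this forces $\sigma\le Cb^{1/2}\le b^{1/4}$. Hence Lemma \ref{l:core} applies at $(\bar x,\bar t)$, and we use it with $\eps':=\frac14\gamma c_2\kappa$. Here $E=b(M-I)$ and $\frac\kappa2\le|M-I|\le\kappa\le\kappa_1$, so Lemma \ref{l:F} gives
\[
\frac{E:F}{|E|}\le-\gamma c_2b^2|M-I|+\eps'b^2\le-\tfrac14\gamma c_2\kappa b^2 .
\]
For small $b$ this contradicts \eqref{touch}, whose right-hand side is at least $-Cb^{5/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
\emph{Admissible data exist.} Let $\Lambda_0:=\|\tilde w\|_{C^4(\Ombar)}+2$. Take $\varphi\in C_0^\infty(B_{2\rho};[0,1])$ with $\varphi=1$ on $\Bb_\rho$ and $|\na\varphi|\le2/\rho$, and define
\[
v^\tau:=\frac Ak\Big(\tau+\frac b2|x|^2\Big)^{-k},\qquad u_0:=\varphi\,Q^{-1}(\chi v^\tau)+(1-\varphi)\tilde u,\qquad v_0:=\varphi v^\tau+(1-\varphi)\tilde v .
\]
Then $(u_0,v_0,\tilde w)$ lies in $X$, and both norms in \eqref{A1} vanish. Condition \eqref{A2} holds with a number $\Lambda$ that does not depend on $\tau\in(0,1)$. With $C''$ independent of $\rho$ and $\tau$ we have
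\[
\|u_0-\tilde u\|_{L^2(\Om)}^2+\|v_0-\tilde v\|_{W^{1,2}(\Om)}^2\le C''\int_{B_{2\rho}}|x|^{-4\gamma}\,dx,
\]
and this tends to zero with $\rho$ because $4\gamma<n$. We let $\mathcal O$ be the set of admissible data. Then (i) holds.

\emph{The inequalities \eqref{H} persist.} Take any data in $\mathcal O$. At $t=0$, \eqref{A1} gives $E=o(1)$, $\na^3z=o(1)$ and $|\na z|^2\le Cbz$ in $\Bb_\rho$. From $Q(u_0)=\chi v_0+\Phi(\cdot,0)$ and Lemma \ref{l:Phi} (ii) we get $\theta=1+o(1)$ and $\na\theta=o(1)z^{-1/2}$. Then $z_t=-1+O(b)$ by \eqref{zeq}. So all inequalities in \eqref{H} are strict at $t=0$.

If \eqref{H} holds on $[0,t_1]$, then all its inequalities are strict on $[0,t_1]$, by Lemmata \ref{l:basic} (iv), \ref{l:theta}, \ref{l:third} and \ref{l:hess}. The quantities involved are continuous by Lemma \ref{l:loc}. Hence \eqref{H} and \eqref{imp1} hold on all of $[0,\Tmax)$. In particular, $T:=\Tmax\le3\tau<\eta$, and $u$ is bounded outside $B_\rho$.

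\emph{The profile.} By \eqref{H}, $u$ is bounded away from zero in $\Om\times(0,T)$. If the decreasing function $\zeta$ had a positive limit at $T$, then $u$ would also be bounded above, contrary to Lemma \ref{l:loc}. Hence $\zeta(t)\to0$ as $t\nearrow T$. By \eqref{imp1}, $z(\cdot,t)$ converges uniformly in $\Bb_\rho$ to a function $z_T$, and
\[
z(x,t)=z_T(x)+(1+O(b))(T-t).
\]
Let $x_*\in B_\rho$ be an accumulation point of $x(t)$ as $t\nearrow T$. Passing to the limit in \eqref{convex}, we find $z_T(x)=(1+O(\kappa))\frac b2|x-x_*|^2$. Therefore
\[
z=(1+O(\kappa+b))\,h,\qquad\theta=1+O(b),\qquad|\na v|=Az^{-\gamma}|\na z|\le\sqrt{3b}\,Az^{\frac12-\gamma}.
\]
If $\kappa$ and $b$ are small in terms of $n,m,\eps$, this is \eqref{profile}.
\end{proof}

\section{The exponent $2-\frac4n$. Proof of Theorem \ref{T2}}\label{s4}
For $m\ge2-\frac4n$, the profile would lose more cells near $x_*$ than diffusion and taxis can bring in. We make this precise by a local mass balance.

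\begin{proof}[Proof of Theorem \ref{T2}]
The assumptions on $m$ mean that $\gamma>1$ and $n\le4\gamma$. Suppose that a solution with the stated bounds exists, and assume that $x_*=0$ and $\rho\le1$. In this proof, $C$ may depend on the solution, but not on the numbers $R$ and $l$ below. By \eqref{D} and \eqref{wrep}, and since $m\gamma=2\gamma-1$, we have in $B_\rho\times[0,T)$
\[
u\le C|x|^{-2\gamma},\qquad|\cP(u)|\le C|x|^{2-4\gamma},\qquad|\na v|+|\na w|\le C|x|^{1-2\gamma}.
\]
Let $R\ge1$, and let $l\in(0,1)$ be so small that $r:=Rl<\rho/2$ and $2l^2<T$. Choose $\varphi\in C_0^\infty(B_{2r};[0,1])$ with $\varphi=1$ on $B_r$ and $r|\na\varphi|+r^2|\Delta\varphi|\le C$. The derivatives of $\varphi$ are supported in $\{r\le|x|\le2r\}$, so that
\begin{align*}
\frac d{dt}\int_\Om u\varphi+\mu\int_\Om u^2\varphi&\le\int_\Om\cP(u)\Delta\varphi+\int_\Om u\,\na(\chi v+\xi w)\cdot\na\varphi+\mu\int_\Om u\varphi\\
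&\le Cr^{n-4\gamma}+\mu\int_\Om u\varphi .
\end{align*}
For $t\in[T-2l^2,T-l^2]$ we have $\int_\Om u\varphi\le Cr^nl^{-2\gamma}$ and $u\ge K^{-1}(2l^2+|x|^2)^{-\gamma}$ in $B_r$. We integrate over this time interval and divide by $l^{n+2-4\gamma}$ to obtain
\[
\int_{B_R}(2+|y|^2)^{-2\gamma}\,dy\le CR^{n-4\gamma}+CR^nl^{2\gamma-2}.
\]
Since $\gamma>1$, the last term disappears as $l\to0$. Now let $R\to\infty$. If $n<4\gamma$, the right-hand side tends to zero while the left-hand side increases. If $n=4\gamma$, the right-hand side is constant while the left-hand side diverges. Both cases are contradictory.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BFL} T.~Black, M.~Fuest, J.~Lankeit, Relaxed parameter conditions for chemotactic collapse in logistic-type parabolic-elliptic Keller--Segel systems, arXiv:2005.12089.
\bibitem{BK} J.~Bricmont, A.~Kupiainen, Universality in blow-up for nonlinear heat equations, \emph{Nonlinearity} 7 (1994), 539--575.
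\bibitem{CF} X.~Cao, M.~Fuest, Finite-time blow-up in fully parabolic quasilinear Keller--Segel systems with supercritical exponents, arXiv:2409.19388.
\bibitem{CL} M.~A.~J.~Chaplain, G.~Lolas, Mathematical modelling of cancer invasion of tissue: dynamic heterogeneity, \emph{Netw. Heterog. Media} 1 (2006), 399--439.
\bibitem{CS} T.~Cie\'slak, C.~Stinner, Finite-time blowup and global-in-time unbounded solutions to a parabolic-parabolic quasilinear Keller--Segel system in higher dimensions, \emph{J. Differential Equations} 252 (2012), 5832--5851.
\bibitem{Fu} M.~Fuest, Approaching optimality in blow-up results for Keller--Segel systems with logistic-type dampening, arXiv:2007.01184.
\bibitem{Ha} Z.~Hassan, Global existence of weak solutions to chemotaxis models with porous medium diffusion, linear production, and logistic source on $\R^N$, arXiv:2608.18416.
\bibitem{Ji} J.~Jiang, An explicit logistic damping criterion for boundedness in a fully parabolic Keller--Segel system, arXiv:2608.03869.
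\bibitem{Jin} C.~Jin, Boundedness and global solvability to a chemotaxis-haptotaxis model with slow and fast diffusion, \emph{Discrete Contin. Dyn. Syst. Ser. B} 23 (2018), 1675--1688.
\bibitem{LSU} O.~A.~Lady\v zenskaja, V.~A.~Solonnikov, N.~N.~Ural'ceva, \emph{Linear and Quasi-linear Equations of Parabolic Type}, Amer. Math. Soc., Providence, 1968.
\bibitem{LL} Y.~Li, J.~Lankeit, Boundedness in a chemotaxis-haptotaxis model with nonlinear diffusion, \emph{Nonlinearity} 29 (2016), 1564--1595; arXiv:1508.05846.
\bibitem{Lie} G.~M.~Lieberman, \emph{Second Order Parabolic Differential Equations}, World Scientific, 1996.
\bibitem{LWZ} J.~Liu, Y.~Wang, T.~Zhou, Finite time blowup for Keller--Segel equation with logistic damping in three dimensions, arXiv:2504.12231.
\bibitem{MZ} F.~Merle, H.~Zaag, Stability of the blow-up profile for equations of the type $u_t=\Delta u+|u|^{p-1}u$, \emph{Duke Math. J.} 86 (1997), 143--195.
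\bibitem{STW} Ph.~Souplet, S.~Tayachi, F.~B.~Weissler, Exact self-similar blow-up of solutions of a semilinear parabolic equation with a nonlinear gradient term, \emph{Indiana Univ. Math. J.} 45 (1996), 655--682.
\bibitem{Ta} Y.~Tanaka, Blow-up in a quasilinear parabolic-elliptic Keller--Segel system with logistic source, arXiv:2103.00159.
\bibitem{TZK} H.~Tang, J.~Zheng, Y.~Ke, Eventual smoothness and sharp asymptotics in a four-dimensional Keller--Segel system with quadratic logistic degradation, arXiv:2611.40676.
\bibitem{TW} Y.~Tao, M.~Winkler, A chemotaxis-haptotaxis model: the roles of nonlinear diffusion and logistic source, \emph{SIAM J. Math. Anal.} 43 (2011), 685--704.
\bibitem{Wa} Y.~Wang, Boundedness in the higher-dimensional chemotaxis-haptotaxis model with nonlinear diffusion, \emph{J. Differential Equations} 260 (2016), 1975--1989.
\bibitem{W10} M.~Winkler, Boundedness in the higher-dimensional parabolic-parabolic chemotaxis system with logistic source, \emph{Comm. Partial Differential Equations} 35 (2010), 1516--1537.
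\bibitem{W11} M.~Winkler, Blow-up in a higher-dimensional chemotaxis system despite logistic growth restriction, \emph{J. Math. Anal. Appl.} 384 (2011), 261--272.
\bibitem{W13} M.~Winkler, Finite-time blow-up in the higher-dimensional parabolic-parabolic Keller--Segel system, \emph{J. Math. Pures Appl.} 100 (2013), 748--767.
\bibitem{Wo} G.~Wolansky, A critical parabolic estimate and application to nonlocal equations arising in chemotaxis, \emph{Appl. Anal.} 66 (1997), 291--321.
\bibitem{ZL} Q.~Zhang, Y.~Li, Boundedness in a quasilinear fully parabolic Keller--Segel system with logistic source, arXiv:1504.01293.
\bibitem{Z17} J.~Zheng, Boundedness of solutions to a quasilinear higher-dimensional chemotaxis-haptotaxis model with nonlinear diffusion, \emph{Discrete Contin. Dyn. Syst.} 37 (2017), 627--643.
\bibitem{Z20} J.~Zheng, A new result for boundedness of solutions to a quasilinear higher-dimensional chemotaxis-haptotaxis model with nonlinear diffusion, arXiv:2011.09072.
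\end{thebibliography}
\end{document}
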